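\documentclass[leqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title{Rounding fractional packings in dense hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a fixed $r$-uniform hypergraph on $q$ vertices. We show that a fractional $F$-packing with weights $O(n^{r-q})$ in an arbitrary $n$-vertex host can be rounded to an edge-disjoint packing with a loss of only $n^{r-1+o(1)}$ copies. The exponent is best possible, and no minimum degree or quasirandomness is assumed. For matchings in $k$-uniform hypergraphs the loss is constant, and we show that deciding whether there is a matching that exceeds this fractional bound by $c$ is fixed parameter tractable in $c$. This extends a theorem of Han and Keevash on matchings above the minimum codegree.
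\end{abstract}

\maketitle

\section{Introduction}

Many problems in combinatorics, from tilings to the existence of designs, ask for a large matching in a hypergraph. Finding a maximum matching is NP-hard \cite{Karp}, while the fractional relaxation is a linear program. It is therefore important to know when the relaxation gives almost the right answer.

The theory of Keevash and Mycroft \cite{KM} suggests that in dense situations there are only two obstructions. Space barriers are detected by the linear program. Divisibility barriers are not, but they cost very little. Results of this kind usually assume large minimum degree or quasirandomness. In this paper we assume only that the fractional solution has no unusually large weights, and we show that the cost of rounding it is essentially the cost of a divisibility barrier.

\subsection{Packings and fractional packings}
An \emph{$r$-graph} $G$ is a family of $r$-subsets (edges) of a vertex set, and $e(G)$ is its number of edges. Its \emph{minimum codegree} $\delta_{r-1}(G)$ is the least number of edges containing an $(r-1)$-set. Fix an $r$-graph $F$ with $q>r\ge1$ vertices and at least one edge. An \emph{$F$-packing} of $G$ is a set of edge-disjoint copies of $F$. A \emph{fractional $F$-packing} $x$ gives each copy a non-negative weight so that every edge receives total weight at most $1$. Its size $|x|$ is the sum of the weights, and it is a \emph{fractional decomposition} if every edge receives exactly $1$. For $r=1$ and $F$ complete, copies are just $q$-sets of vertices, and we recover matchings and fractional matchings.

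Write $K_q^r$ for the complete $r$-graph on $q$ vertices. The basic divisibility barrier is as follows.

\begin{construction}\label{con}
Let $G$ be a vertex-disjoint union of copies of $K_v^r$, where $v>q$ and $q-r+1$ does not divide $v-r+1$.
\end{construction}

Uniform weights give a fractional $K_q^r$-decomposition of $G$. In an integral packing, however, every $(r-1)$-subset of every component lies in an uncovered edge of that component. So rounding loses $\Omega(e(G)/v)$ copies, which is $\Omega(n^{r-1})$ when $G$ has one component on $n$ vertices.

Haxell and R\"odl \cite{HR} for graphs, and R\"odl, Schacht, Siggers and Tokushige \cite{RSST} in general, proved that the loss is always $o(n^r)$. No power saving is possible without a further hypothesis, as the loss can be $n^{2-o(1)}$ for triangles (see \cite{BHKNW}). When the weights are small, the R\"odl nibble does save a power. The theorem of Gould and Kelly \cite{GK}, which they believe to be the limit of the pure nibble, gives $n^{3/2+o(1)}$ for triangles and $n^{2-2/(q+1)+o(1)}$ for $K_q^2$. The order $n^{r-1}$ is reached by the methods behind the existence of designs, due to Keevash \cite{Kee} and to Glock, K\"uhn, Lo and Osthus \cite{GKLO}. These need a host with strong extension properties, such as a typical or nearly complete one. See Table~\ref{tab}.

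\begin{table}[h]
\centering
\caption{Edges left by a $K_q^r$-packing, $r\ge2$, given a fractional decomposition.}\label{tab}
\begin{tabular}{|c|c|c|}\hline
\textbf{Reference}&\textbf{Hypothesis}&\textbf{Uncovered edges}\\\hline
\cite{HR,RSST}&none&$o(n^r)$\\\hline
\cite{GK}&weights $O(n^{r-q})$&$n^{r-(q-r)/(\binom qr-1)+o(1)}$\\\hline
\cite{Kee,GKLO}&typical or nearly complete host&$O(n^{r-1})$\\\hline
This work&weights $O(n^{r-q})$&$n^{r-1+o(1)}$\\\hline
\end{tabular}
\end{table}

\subsection{Algorithms}
For matchings in a $k$-graph $H$ one can hope to decide exactly whether a divisibility barrier is present. Keevash, Knox and Mycroft \cite{KKM} did this for perfect matchings when $\delta_{k-1}(H)\ge(1/k+\e)n$, and Han \cite{Han} when $\delta_{k-1}(H)\ge n/k$. Han and Keevash \cite{HK} then showed that finding a matching of size $\delta_{k-1}(H)+c$ is fixed parameter tractable in $c$. Other minimum degree conditions were treated by Han and Treglown \cite{HT} and by Gan and Han \cite{GH}, in terms of fractional thresholds that are now known through the proof of Feige's conjecture (see \cite{MS}).

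\subsection*{Main results}
For a vertex set $S$, let $x[S]$ be the total weight of the copies whose vertex set contains $S$. We call $x$ \emph{$D$-spread} if $x[S]\le D^{r-|S|}$ whenever $r<|S|\le q$.

\begin{theorem}\label{thm:main}
For every $F$ and $\e>0$ the following holds for large $n$. Let $G$ be an $r$-graph on $n$ vertices, let $1\le D\le n$, and let $x$ be a $D$-spread fractional $F$-packing of $G$. Then the copies of positive weight contain an $F$-packing of size at least
\[|x|-n^{\e}\lceil e(G)/D\rceil .\]
\end{theorem}

The uniform weights in Construction~\ref{con} are $\Omega(v)$-spread. So for cliques the bound is sharp for every $D$, apart from the factor $n^\e$. Here are two consequences.

\begin{corollary}\label{cor:flat}
For every $F$ and $\e>0$, large $n$ and any $K\ge1$, an $n$-vertex $r$-graph with a fractional $F$-packing $x$ whose weights are at most $Kn^{r-q}$ has an $F$-packing of size at least $|x|-Kn^{r-1+\e}$.
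\end{corollary}

\begin{proof}
We have $x[S]\le q!Kn^{r-|S|}$, so we can apply Theorem~\ref{thm:main} with $\e/2$ and $D=n/(q!K)$. If $D<1$ the claim is trivial.
\end{proof}

For example, if all edges of $G$ lie in the same number $n^{q-r-o(1)}$ of copies of $F$, then some $F$-packing misses only $n^{r-1+o(1)}$ edges. Next, let $\delta_F^*$ be the infimum of those $\delta$ for which every large $n$-vertex $r$-graph of minimum codegree at least $\delta n$ has a fractional $F$-decomposition.

\begin{corollary}\label{cor:thr}
For every $F$ and $\e>0$, every large $n$-vertex $r$-graph $G$ with $\delta_{r-1}(G)\ge(\delta^*_F+\e)n$ has an $F$-packing missing at most $n^{r-1+\e}$ edges.
\end{corollary}

\begin{proof}
Let $m=\lceil\log^2n\rceil$. By Chernoff's inequality, all but a proportion $1/n$ of the $m$-sets containing a given edge induce minimum codegree at least $(\delta_F^*+\e/2)m$. Add up fractional decompositions of all such $m$-sets and divide by $\binom{n-r}{m-r}$. Every edge receives weight in $[1-1/n,1]$ and every copy has weight at most $(m/n)^{q-r}$. Now apply Corollary~\ref{cor:flat} with $\e/2$.
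\end{proof}

For matchings we obtain an exact result. For an $n$-vertex $k$-graph $H$, let $\nu_K(H)$ be the largest size of a fractional matching with all weights at most $Kn^{1-k}$. This is the value of a linear program.

\begin{theorem}\label{thm:fpt}
For all integers $k\ge2$ and $K\ge1$ there is $C$ such that every $k$-graph $H$ has a matching of size at least $\nu_K(H)-C$. Moreover, given $c\ge0$ and an integer $m\le\nu_K(H)+c$, one can decide deterministically in time $C^{c+1}n^{O(k)}$ whether $H$ has a matching of size $m$. If it does, a randomised algorithm finds one in the same expected time.
\end{theorem}

There is no assumption on $H$. For instance, if the maximum vertex degree $d$ is $\Omega(n^{k-1})$, then matching above the bound $e(H)/d$ is fixed parameter tractable. The following fact shows that the tractability result of \cite{HK} is also a special case, although the search in \cite{HK} is deterministic.

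\begin{fact}
If $K=k^k$ then $\nu_K(H)\ge m:=\min\{\delta_{k-1}(H),\lfloor n/k\rfloor\}$.
\end{fact}

\begin{proof}
Assume $m\ge1$. By the minimax theorem it suffices to find, for each probability vector $y$ on $V(H)$, a random edge $e$ with $\E\, y(e)\le1/m$ that takes each value with probability at most $K/(mn^{k-1})$. Let $L$ consist of the $n-m$ vertices of least $y$-weight. Choose a uniformly random $(k-1)$-set $S\sub L$, and complete it to an edge by a uniformly random vertex $v$ from among $m$ of its neighbours. Then $\E\,y(S)\le y(L)/m$ and $\E\,y(v)\le(1-y(L))/m$. The bound on probabilities follows from $\binom{n-m}{k-1}\ge(n/k)^{k-1}$.
\end{proof}

\section{Preliminaries}

\subsection{Overview}
As in the vortex of iterative absorption \cite{GKLO}, we repeatedly cover all edges outside a sparse reserve. We have no absorbers, and there is no slack in the linear program, so we must keep the fractional problem on the reserve solvable with great accuracy. A random choice does not do this. For triangles in a tripartite graph, each vertex must keep equal degrees to the other two parts, and random fluctuations already cost $n^{3/2}$ edges.

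The key point is that, up to a small power of $n$, there are only $e(G)/D$ delicate linear conditions of this kind, whatever the host. They come from the large eigenvalues of an operator with small Hilbert--Schmidt norm. We meet these conditions almost exactly, by using the nibble to produce a supply of compatible options and then choosing among the options by convexity. All other errors are repaired by changing the fractional weights.

\subsection{Three tools}
If $a$ is a weighting of some objects and $f$ is a function on them, we write $f(a)=\sum_Ta_Tf(T)$. We identify a set with its indicator weighting.

Our first tool is a nibble with test functions, in the spirit of Ehard, Glock and Joos \cite{EGJ}. We need exponentially many tests, so we give a proof. It uses the device of wasting vertices from Alon, Kim and Spencer \cite{AKS}. We use Freedman's inequality \cite{Fre}: a martingale with increments at most $b$ in absolute value and total conditional variance at most $V$ ever deviates by $\lambda$ with probability at most $2\exp(-\lambda^2/(2V+2b\lambda))$.

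\begin{lemma}\label{lem:nib}
Let $\eta>0$ be small in terms of $k$, and put $\kappa=\eta^{2k+6}$. Let $a$ be a fractional matching in a multihypergraph with at most $e^{1/\eta}$ vertices and edges of size between $1$ and $k$, in which every pair of vertices has weight at most $\kappa$. For $j=1,2$ let $d_j\ge1$ and let $\mathcal F_j$ be a family of at most $e^{d_j/\eta}$ functions from the edges to $[-1,1]$. Then there is a matching $M$ with
\[|f(M)-f(a)|\le\eta\,|f|(a)+d_j/\kappa\qquad\text{for all }f\in\mathcal F_j,\ j=1,2.\]
\end{lemma}

\begin{proof}
Adding isolated vertices, assume that there are $n\ge1/\kappa$ vertices. Put $\xi=\eta/10$, $a'=(1-\xi)a$ and $p_i=(1-1/n)^i$. We run a process until $p_i\le\xi$, which takes at most $n/\xi$ steps. Initially all vertices are alive. Let $Z_S(i)=p_i^{-|S|}$ if all of $S$ is alive after $i$ steps and $Z_S(i)=0$ otherwise, and let $L_v=\sum_{T\ni v}a'_TZ_{T\sm\{v\}}$. If some $L_v$ exceeds $1$ we stop and freeze all variables. Otherwise at most one of the following happens in the next step. An edge $T$ is added to $M$ and its vertices die, with probability $a'_Tp_iZ_T/n$. A living vertex $v$ dies alone, with probability $(1-L_v)/n$. Thus each living vertex dies with probability exactly $1/n$, and two given vertices die together with probability $O(\kappa\xi^{-k}/n)$.

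Consider $X=\sum_{|S|\le k}c_SZ_S$, where $c_S\ge0$ and $\sum_{S\ni v}c_S\le\rho$ for all $v$. An increment of $X$ has size $O(\rho\xi^{-k})$. Its conditional absolute mean is $O(\xi^{-k}X(0)/n)$ and its conditional mean is $O(\kappa\xi^{-2k}X(0)/n)$. So the total drift is at most $\xi X(0)/4$, and the total conditional variance is $O(\rho\xi^{-2k-1}X(0))$. By Freedman's inequality, for $t>0$,
\begin{equation}\label{eq:fr}
\mathbb P\big(\max_i|X(i)-X(0)|>\xi X(0)/2+t\big)\le2\exp(-\eta^{2k+3}t/\rho).
\end{equation}
Take $X=L_v$, $\rho=\kappa$ and $t=\xi/4$. As $L_v(0)\le1-\xi$, a union bound shows that the process stops early with probability at most $1/4$.

Now let $0\le f\le1$, and take $X=\sum_Tf(T)a'_TZ_T$ and $\rho=1$. The increments of $f(M)$ lie in $[0,1]$ and have conditional means $p_iX(i)/n$, and $\sum_ip_i/n\in[1-\xi,1]$. By \eqref{eq:fr} and Freedman's inequality again, the probability that the process finishes with $|f(M)-f(a)|>4\xi f(a)+2t$ is at most $4\exp(-\eta^{2k+3}t)$. Apply this to the positive and negative parts of each $f\in\mathcal F_j$, with $t=d_j\eta^{-2k-5}$. The process succeeds with probability at least $1/2$.
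\end{proof}

The second tool makes the exact choices.

\begin{lemma}\label{lem:sel}
Let $W$ be a normed space of dimension $d$. Let $\mathcal C_1,\dots,\mathcal C_m$ be finite non-empty sets of linear functionals on $W$ of norm at most $b$, and let $\lambda$ be a linear functional. If $\sum_i\max_{c\in\mathcal C_i}c(w)\ge\lambda(w)-t$ whenever $\|w\|\le1$, then there are $c_i\in\mathcal C_i$ with $\|\sum_ic_i-\lambda\|\le t+2bd$.
\end{lemma}

\begin{proof}
By the minimax theorem, some point of $\sum_i\operatorname{conv}\mathcal C_i$ is within distance $t$ of $\lambda$. By the Shapley--Folkman lemma \cite{Starr}, this point is a sum of points $c_i\in\operatorname{conv}\mathcal C_i$ of which all but $d$ lie in $\mathcal C_i$. Replace the exceptions by arbitrary members of their sets.
\end{proof}

The third is a form of the boosting argument of \cite{GKLO}. We apply it only to auxiliary hypergraphs, never to $G$.

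\begin{lemma}\label{lem:boost}
Let $\theta>0$ be small and $v$ large in terms of $q$. Let $J$ be an $r$-graph on $v$ vertices with $\delta_{r-1}(J)\ge(1-\theta)v$, and let $h:J\to[1-\theta,1]$. Then the $q$-cliques of $J$ can be given weights in $[0,2/\binom{v-r}{q-r}]$ so that each edge $e$ receives exactly $h(e)$.
\end{lemma}

\begin{proof}
The constant weight $1/\binom{v-r}{q-r}$ has error $O(\theta)$ at each edge. The inclusion matrix of $r$-subsets against $q$-subsets of a $(q+r)$-set is invertible \cite{Got}. So in any $(q+r)$-clique containing $e$ there are bounded signed weights on the $q$-cliques that give $1$ to $e$ and $0$ to all other edges. Correct the error at each $e$ by averaging these over the $\Omega(v^q)$ such cliques. Each weight changes by $O(\theta v^{r-q})$ in total.
\end{proof}

\section{The rounding procedure}\label{sec:proc}

In this section we describe one round of the procedure in four lemmas, and deduce Theorem~\ref{thm:main}. The lemmas are proved in the next three sections.

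We work with a finite family of \emph{tiles}. A tile $T$ has a set $V(T)$ of $q$ vertices, a non-empty set $E(T)$ of edges of $G$ inside $V(T)$, and a value $\val(T)\in[0,1]$. We write $T\ni e$ for $e\in E(T)$. Packings, fractional packings and $x[S]$ are defined as before. The \emph{load} of an edge is $x(e)=\sum_{T\ni e}x_T$, and $x(e,f)=\sum_{T\ni e,f}x_T$ for distinct edges $e,f$. Note that $x(e,f)\le x[e\cup f]$ and $|e\cup f|>r$. Put $\ell=\binom qr$.

Let $a$ be large in terms of $q$, fix $\beta>0$, let $n$ be large and put
\[s=n^\beta,\qquad\sigma=s^{-4\ell-9},\qquad\delta=\sigma s^{-q2^q},\qquad\tau=\delta/s.\]
Constants in $O(\cdot)$ may depend on $q$ and $\beta$. The input to a round is a $D$-spread fractional packing $x$ of $G$ with $s^a\le D\le n$, and a number $N\ge\max\{e(G),D\}$. A quantity is \emph{tiny} if it is at most $s^C/D$, and \emph{negligible} if it is at most $s^CN/D$, where $C$ depends only on $q$ and not on $a$ or $\beta$. We write $\Delta$ for a negligible quantity, which may change from line to line. By the choice of $a$, tiny quantities are smaller than each of the powers of $1/s$ with which we compare them.

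We first pad $x$. For each edge $e$ and each $q$-set containing it, add a tile on that set with $e$ as its only edge, value $0$ and weight $(1-x(e))/\binom{n-r}{q-r}$. Now all loads equal $1$, and $x[S]=O(D^{r-|S|})$ for $r<|S|\le q$.

Given a partition $G=A\cup R$ into \emph{active} and \emph{reserve} edges, call a tile \emph{inner}, \emph{pendant} or \emph{outer} according as it has zero, one or at least two active edges.

\begin{lemma}[Reweighting]\label{lem:rew}
There are a partition $G=A\cup R$ with $|R|\le N(\log n)^3/s$ and a non-negative weighting $z=y+p+u$, with inner part $y$, pendant part $p$ and outer part $u$, such that
\begin{enumerate}[label=\textup{(Z\arabic*)}]
\item $|\val(z)-\val(x)|+\sum_{e\in G}|z(e)-1|\le\Delta$;
\item $z[S]=O((D/s)^{r-|S|})$ whenever $r<|S|\le q$;
\item $z(e)=1$ and $p(e)\ge\delta$ for all $e\in A$;
\item $u(f)=O(\tau)$, $p(f)=O(\sigma)$ and $y(f)=1+O(\sigma)$ for all $f\in R$.
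\end{enumerate}
\end{lemma}

Fix these objects. A \emph{price} $h$ consists of real numbers $h(f)$ for $f\in R$ and one more real number $h_*$. We write $\|h\|$ for its maximum norm, and put
\[h(T)=h_*\val(T)+\sum_{f\in E(T)\cap R}h(f),\qquad\En(h)=\sum_Ty_T|h(T)|,\qquad\En_f(h)=\sum_{T\ni f}y_T|h(T)|.\]
Prices with small $\En(h)$ are the delicate conditions mentioned in the overview.

\begin{lemma}[Few conditions]\label{lem:few}
There is a linear space $W$ of prices, of negligible dimension, such that every price $h$ can be written as $w+h'$ with $w\in W$, $\|w\|=O(\|h\|)$, $h'_*=0$ and $\|h'\|_1=O(\En(h)+\|h\|)$.
\end{lemma}

Call $Y\sub R$ \emph{light} if, for all $e\in R$ and all $w\in W$ with $\|w\|\le1$,
\begin{equation}\label{eq:light}
\sum_{f\in Y\sm\{e\}}y(e,f)=O(1/s)\qquad\text{and}\qquad\sum_{f\in Y}\En_f(w)\le O(1/s)\En(w)+\Delta.
\end{equation}

\begin{lemma}[Covering]\label{lem:cov}
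There is a packing $M$ whose set $Y$ of reserve edges is light, such that $|w(M)-w(p+u)|\le\Delta\|w\|$ for all $w\in W$.
\end{lemma}

\begin{lemma}[Repair]\label{lem:rep}
For such $M$ and $Y$, there is a fractional packing $x'\le2y$ of $R\sm Y$ with $\val(M)+\val(x')\ge\val(x)-\Delta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the copies of positive weight as tiles, each of value $1$, and with $N=\max\{e(G),D\}$. Take $a$ so large that the loss in Lemma~\ref{lem:rep} is at most $s^aN/D$, and put $\beta=\e/(2a)$. By (Z2), the output $x'$ of a round is $D/(s\log n)$-spread, and it uses no edge of $M$. So we may repeat with $R\sm Y$, $x'$, $D/(s\log n)$ and $N(\log n)^3/s$ in place of $G$, $x$, $D$ and $N$. Each round multiplies $N/D$ by $(\log n)^4$.

After at most $1/\beta$ rounds we have $D<s^a$. We discard the remaining fractional packing, whose value is at most $N\le s^aN/D$. The packings found in the rounds are edge-disjoint. In terms of the original parameters, the total loss of value is $s^a(\log n)^{O(1)}N/D\le n^\e\lceil e(G)/D\rceil$. Finally, delete the tiles of value $0$.
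\end{proof}

\section{Reweighting}

Here we prove Lemma~\ref{lem:rew}. We first solve the problem exactly on a complete hypergraph of labels, and then transfer the solution to $G$ by labelling its vertices at random.

\subsection{A template}
Let $\Lambda$ be a set of $n^3$ labels. Choose $\lceil s^{r-1}\log^2n\rceil$ \emph{blocks} $B\sub\Lambda$, putting each label in each block independently with probability $1/s$. By Chernoff's inequality we can fix an outcome in which every $(r-1)$-set lies in between $1$ and $2\log^2n$ blocks, and any $j\le2^q$ blocks have between $|\Lambda|/(2s^j)$ and $2|\Lambda|/s^j$ common labels.

Let $\mathsf R$ be the family of $r$-sets contained in a block, and let $\mathsf A$ be its complement. Assign each member of $\mathsf R$ to one block containing it, and let $J_B$ be the $r$-graph on $B$ of the sets assigned to $B$. The density of $\mathsf R$ is $O(\log^2n/s)$, and $\mathsf A$ and all $J_B$ have relative minimum codegree $1-O(\log^2n/s)$.

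Let $\mathsf P$ be the family of $q$-sets with exactly one $r$-subset in $\mathsf A$. We can extend any $e\in\mathsf A$ to a member of $\mathsf P$ one label at a time: choose a block through each $(r-1)$-subset of the current set, and take the next label from their intersection. Hence a proportion at least $4s^{-q2^q}$ of the $q$-sets containing $e$ lie in $\mathsf P$.

Apply Lemma~\ref{lem:boost} to $\mathsf A$ and to each $J_B$, where $1-h(e)$ is the average of $\sigma1_{\mathsf P}+\tau$ over the $q$-subsets of $\Lambda$ containing $e$. Let $m_0$ be the sum of the resulting weightings, multiplied by $\binom{|\Lambda|-r}{q-r}$. Then $m_0\le2$ on cliques of $\mathsf A$, $m_0=O(s^{q-r})$ on cliques of the $J_B$, and $m_0=0$ elsewhere. Put
\[m=m_0+\sigma1_{\mathsf P}+\tau.\]
We have $\tau\le m\le s^q$, and the average of $m$ over the $q$-sets containing any given $r$-set is exactly $1$. A $j$-set with $j>r$ is a clique of at most one $J_B$, so the average of $m$ over the $q$-sets containing it is $O(s^{j-r})$.

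\subsection{Proof of Lemma~\ref{lem:rew}}
Give the vertices of $G$ independent uniformly random labels. Let $R$ be the set of edges whose label set is in $\mathsf R$, and let $A=G\sm R$. Let $m_T$ be the value of $m$ on the labels of $V(T)$ if these are distinct, and $m_T=1$ otherwise. Conditional on the labels of any $r$ or fewer vertices, $m_T$ has mean exactly $1$.

With high probability all labels are distinct, $|R|\le N(\log n)^3/s$ by Markov's inequality, and
\begin{enumerate}[label=(\alph*)]
\item the weighting $xm=(x_Tm_T)$ has all loads $1\pm\tau$;
\item for each $e\in A$, the tiles $T\ni e$ with label set in $\mathsf P$ have $x$-weight at least $2s^{-q2^q}$;
\item $(xm)[S]=O((D/s)^{r-|S|})$ whenever $r<|S|\le q$.
\end{enumerate}
To see (a)--(c), condition on the labels of $S$, where $S=e$ in (a) and (b). The conditional means are given by the template. Changing one other label changes the sum in question by $O(s^qD^{r-|S|-1})$, and these maximal changes add up to $O(s^qD^{r-|S|})$. By the bounded differences inequality, a deviation of $\tau D^{r-|S|}$ has probability $\exp(-\Omega(\tau^2s^{-2q}D))\le e^{-s}$.

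Next we correct the loads and the value. Give functions on tiles the inner product $\langle\phi,\psi\rangle=\sum_Tx_T\phi(T)\psi(T)$. Let $g$ be the orthogonal projection of $T\mapsto m_T-1$ onto the span of $\val$ and the indicators of the events $T\ni e$. Then $x(m-g)$ has exactly the same loads and value as $x$.

If $|V(T)\cap V(T')|\le r$, then conditioning on the shared labels shows that $m_T$ and $m_{T'}$ are uncorrelated. For fixed $T$, the remaining tiles $T'$ have total weight $O(1/D)$. Therefore every unit vector $\phi$ satisfies
\[\E\langle m-1,\phi\rangle^2\le s^{2q}\sum_{|V(T)\cap V(T')|>r}x_Tx_{T'}\frac{\phi(T)^2+\phi(T')^2}2=O(s^{2q}/D).\]
Summing over an orthonormal basis of the span gives $\E\langle g,g\rangle=O(s^{2q}N/D)$. So we can fix a labelling with all the properties above for which $\langle g,g\rangle$ is negligible.

Let $g'(T)=g(T)$ if $|g(T)|\le\tau$ and $g'(T)=0$ otherwise. Then $z=x(m-g')$ is non-negative. It satisfies (Z1), since $\sum_Tx_T|g(T)-g'(T)|\le\langle g,g\rangle/\tau$. Its loads are $1\pm2\tau$ by (a), it has $p(e)\ge2\delta$ for $e\in A$ by (b), and it satisfies (Z2) by (c). A tile with a reserve edge has $m_T=\tau$ if it is outer and $m_T\le\sigma+\tau$ if it is pendant, which gives (Z4).

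Finally, rescale the pendant tiles at each $e\in A$ to make $z(e)=1$. The factors lie in $[1/2,2]$ and the total change of weight is negligible. So (Z3) holds and the other properties persist.\qed

\section{Covering the active edges}

In this section we prove Lemma~\ref{lem:cov}. We use Lemma~\ref{lem:nib} twice, with $k=2\ell$ and with $\eta$ equal to $\tau$ and then $1/s$. The family $\mathcal F_1$ has $n^{O(1)}$ members, and we take $d_1=1$. The family $\mathcal F_2$ consists of boundedly many functions for each $w$ in the unit ball of $W$. These depend on $w$ with Lipschitz constant $n^{O(1)}$, so it suffices to test a net of size $\exp(O(\dim W\log n))$, and we take $d_2=\dim W+1$. The additive errors for $\mathcal F_2$ are then negligible. From now on $w\in W$ and $\|w\|\le1$.

Most tests come from a function $\omega:G\to[0,b]$, by summing $\omega/(kb)$ over the members of a hyperedge. Such a test shows that the total $\omega$-weight of the covered edges is $(1\pm\eta)\sum_e\omega(e)\operatorname{load}(e)$, up to an additive error $kbd_j/\kappa$. The error is tiny if $j=1$ and $b$ is tiny, and it is negligible if $j=2$ and $b=O(1/\delta)$. In both applications the loads on $R$ will be $O(1/s)$. So by including the tests for $\omega(f)=y(e,f)$ and $\omega(f)=\En_f(w)$, we ensure that the set of reserve edges covered is light.

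For $e\in A$, let $\mu_e(T)=p_T/p(e)$, a probability distribution on the pendant tiles at $e$. For $f\in R$, the probability $\mu_e(f)$ that the tile contains $f$ is tiny, by (Z2) and (Z3). Let $\bar w(e)$ be the mean of $w(T)$ under $\mu_e$, and define
\[\phi_w(T)=w(T)-\sum_{e\in E(T)\cap A}\bar w(e),\qquad\alpha_w(e)=\sum_T\mu_e(T)|\phi_w(T)|.\]
The map $w\mapsto\phi_w(T)$ is linear and has norm $O(1)$. Also $\phi_w$ has mean zero under each $\mu_e$, so $\phi_w(p)=0$. By (Z3), any packing $M$ that covers $A$ satisfies
\begin{equation}\label{eq:phi}
w(M)-w(p+u)=\phi_w(M)-\phi_w(u).
\end{equation}

\subsection{The outer tiles}
Take two copies of each outer tile $T$: a \emph{compulsory} one of weight $(1-\delta/2)u_T$ and an \emph{optional} one of weight $\delta u_T$. Regard them as hyperedges $E(T)$ on the vertex set $G$. The loads are at most $1-\delta/2$ on $A$ and $O(\tau)$ on $R$, and pair weights are tiny. Let $M_0$ be given by Lemma~\ref{lem:nib} with $\eta=\tau$, for the tests named in this subsection.

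Testing $\phi_w$ on compulsory tiles and its positive part on optional tiles gives
\[\sum_{\text{compulsory }T\in M_0}\phi_w(T)+\sum_{\text{optional }T\in M_0}\max\{\phi_w(T),0\}\ge\phi_w(u)+\big(\tfrac\delta2-O(\tau)\big)|\phi_w|(u)-\Delta.\]
The middle term on the right is non-negative. Apply Lemma~\ref{lem:sel}, offering the functional $\phi_w(T)$ for each compulsory tile, and either $\phi_w(T)$ or $0$ for each optional tile. We obtain $M_1\sub M_0$, containing all compulsory tiles of $M_0$, with
\begin{equation}\label{eq:M1}
|\phi_w(M_1)-\phi_w(u)|\le\Delta\quad\text{for all }w.
\end{equation}

Let $U$ be the set of active edges not covered by $M_1$. For $f\in R$, the test for $\omega(e)=\mu_e(f)$, restricted to compulsory tiles, gives
\begin{equation}\label{eq:U1}
\sum_{e\in U}\mu_e(f)\le\sum_{e\in A}\mu_e(f)\big(p(e)+\delta/2+\tau\big)+\tau\le2p(f)+\tau=O(\sigma).
\end{equation}
As $U$ contains all active edges missed by $M_0$, the test for $\omega=\alpha_w$ gives
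\begin{equation}\label{eq:U2}
\alpha_w(U)\ge\tfrac\delta3\alpha_w(A)-\Delta.
\end{equation}
Call a pendant tile \emph{blocked} if it shares a reserve edge with $M_0$. We test $\omega(f)=\mu_e(f)$ for each $e\in A$, and also $\omega(f)=\sum_{e\in A}\sum_{T\ni f}\mu_e(T)|\phi_w(T)|=O(1/\delta)$. Since the loads on $R$ are $O(\tau)$, we get
\begin{equation}\label{eq:block}
\mu_e(\text{blocked tiles})=O(\tau),\qquad\sum_{e\in A}\ \sum_{T\text{ blocked}}\mu_e(T)|\phi_w(T)|\le O(\tau)\alpha_w(A)+\Delta.
\end{equation}

\subsection{The pendant tiles}
Take $t=\lceil s^{4\ell+7}\rceil$ clones of each $e\in U$. For each clone of $e$ and each ordered pair $(T,T')$ of unblocked pendant tiles at $e$, form a hyperedge of weight $\mu_e(T)\mu_e(T')$ consisting of the clone and the reserve edges of $T$ and $T'$. Clones have load at most $1$, and reserve edges have load $O(t\sigma)=O(s^{-2})$ by \eqref{eq:U1}. A clone of $e$ and a reserve edge $f$ have pair weight at most $2\mu_e(f)$. Two reserve edges $f,f'$ have pair weight at most $(2t/\delta)(p(f,f')+p(f)\max_e\mu_e(f'))$. Both bounds are tiny.

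Apply Lemma~\ref{lem:nib} with $\eta=1/s$. Testing the indicator of the pairs at $e$, we obtain $(1+O(1/s))t$ pairs at each $e\in U$. Let $\mathcal C_e$ be the set of tiles in these pairs. We also test $\chi=\max\{\phi_w(T),\phi_w(T')\}$ and $|\chi|$. A maximum is at least an average, so
\begin{equation}\label{eq:max}
\sum_{e\in U}\max_{T\in\mathcal C_e}\phi_w(T)\ge\sum_{e\in U}\E\big[(\chi-O(1/s)|\chi|)1_{T,T'\text{ unblocked}}\big]-\Delta,
\end{equation}
where on the right $T$ and $T'$ are independent with law $\mu_e$. As $\phi_w(T)$ has mean zero, $\E\chi=\frac12\E|\phi_w(T)-\phi_w(T')|\ge\frac12\alpha_w(e)$. Also $|\chi|\le|\phi_w(T)|+|\phi_w(T')|$. So by \eqref{eq:block} and \eqref{eq:U2}, the right side of \eqref{eq:max} is at least
\[\big(\tfrac12-O(1/s)\big)\alpha_w(U)-O(\tau)\alpha_w(A)-\Delta\ge\big(\tfrac\delta9-O(\tau)\big)\alpha_w(A)-\Delta\ge-\Delta.\]
By Lemma~\ref{lem:sel} with $\lambda=0$, there are $T_e\in\mathcal C_e$ with $|\sum_{e\in U}\phi_w(T_e)|\le\Delta$ for all $w$.

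Now $M=M_1\cup\{T_e:e\in U\}$ is a packing that covers $A$. Its reserve edges lie in the union of two light sets, so they form a light set. Together with \eqref{eq:phi} and \eqref{eq:M1}, this proves Lemma~\ref{lem:cov}.\qed

\section{Repairing the reserve}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Define an operator on $\mathbb R^R$ by $(Ph)(e)=\sum_{f\ne e}y(e,f)h(f)/y(e)$. By (Z4), its operator norms on $\ell_1$ and $\ell_\infty$ are $O(1)$. It is self-adjoint for the inner product with weights $y(e)$, and (Z2) gives
\[\operatorname{tr}P^2=\sum_{e\ne f}\frac{y(e,f)^2}{y(e)y(f)}=O(sN/D).\]
So the span $W_0$ of the eigenvectors with eigenvalue at least $1/s$ in absolute value has negligible dimension.

Given a price $h$, let $\rho(e)$ and $v(e)$ be the $y$-weighted averages of $h(T)$ and $\val(T)$ over the tiles $T\ni e$. Then $\|\rho\|_1=O(\En(h))$, and $h=\rho-h_*v-Ph$ on $R$. Iterating this identity $J=\lceil2r/\beta\rceil=O(1)$ times gives
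\[h=\sum_{j<J}(-P)^j\rho-h_*v'+(-P)^Jh,\qquad\text{where }v'=\sum_{j<J}(-P)^jv.\]
The first sum has $\ell_1$-norm $O(\En(h))$. By the Cauchy--Schwarz inequality, $(-P)^Jh$ is within $\ell_1$-distance $O(n^rs^{-J})\|h\|\le\|h\|$ of its orthogonal projection $w_0$ onto $W_0$. In particular $\|w_0\|=O(\|h\|)$. Let $W$ consist of all prices whose restriction to $R$ lies in $W_0+\mathbb Rv'$, and take $w=w_0-h_*v'$ on $R$ and $w_*=h_*$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rep}]
Let $y^-$ be the part of $y$ on tiles with an edge in $Y$, and let $y^+=y-y^-$. Split $\En=\En^-+\En^+$ accordingly. We will find $y'$ with $0\le y'\le2y^+$ such that $h(z)-h(M)-h(y')\le\Delta$ for all prices with $\|h\|\le1$. This says that
\[|\val(z)-\val(M)-\val(y')|+\sum_{f\in R}|z(f)-1_Y(f)-y'(f)|\le\Delta.\]
By (Z1), the loads of $y'$ then exceed $1$ by a negligible total amount, and removing the excess weight gives $x'$.

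For fixed $h$, the maximum of $h(y')$ is $h(y^+)+\En^+(h)$. By the minimax theorem, it therefore suffices to show that if $\|h\|\le1$ then
\begin{equation}\label{eq:goal}
\Gamma(h):=h(y^-)+h(p+u)-h(M)\le\En^+(h)+\Delta.
\end{equation}
For $f\notin Y$, the coefficient of $h(f)$ in $\Gamma$ is $O(1/s)$, by \eqref{eq:light} and (Z4). For $f\in Y$ it is $z(f)-1=O(1/s)$, and by (Z1) the absolute values of these coefficients have negligible sum. Also $\En^+(h)$ does not depend on the values of $h$ on $Y$. So we may replace those values by the ones in $[-\ell,\ell]$ that minimise $\En^-(h)$.

Write $h=w+h'$ as in Lemma~\ref{lem:few}. Both $\|h'\|_1$ and $\En(w)\le\En(h)+2\|h'\|_1$ are $O(\En(h)+1)$. Hence \eqref{eq:light} gives $\En^-(w)\le O(1/s)\En(h)+\Delta$. By Lemma~\ref{lem:cov},
\begin{equation}\label{eq:Gam}
\Gamma(h)=\Gamma(w)+\Gamma(h')\le\En^-(w)+\Delta+O(1/s)\|h'\|_1\le O(1/s)\En(h)+\Delta.
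\end{equation}

It remains to bound $\En^-(h)$. Let $g$ agree with $h$, except that for $f\in Y$ we let $g(f)$ be the point of $[-\ell,\ell]$ nearest to $w(f)$. Then $|g(f)-w(f)|\le|h'(f)|$ for all $f\in R$. We claim that every inner tile $T$ with an edge in $Y$ satisfies
\[|g(T)|\le|w(T)|+\sum\big\{|h'(e)|:e\in E(T),\ (E(T)\sm\{e\})\cap Y\ne\emptyset\big\}.\]
This is the triangle inequality if $T$ has at least two edges in $Y$. If it has just one, say $f$, then the other terms of $g(T)$ add up to at most $\ell$ in absolute value. So replacing $g(f)$ by $w(f)$ cannot decrease $|g(T)|$, and the claim follows. By minimality and \eqref{eq:light},
\[\En^-(h)\le\En^-(g)\le\En^-(w)+O(1/s)\|h'\|_1\le O(1/s)\En(h)+\Delta.\]
Thus $\En^+(h)\ge\En(h)/2-\Delta$. With \eqref{eq:Gam}, this gives \eqref{eq:goal}.
\end{proof}

\section{The algorithm for matchings}

In this section we prove Theorem~\ref{thm:fpt}. We deduce it from a statement about perfect matchings.

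\begin{theorem}\label{thm:pm}
For all $k$ and $K$ there is $C$ such that the following holds. Suppose we are given an $n$-vertex $k$-graph $H$, a vertex set $Z$, and a perfect fractional matching $x$ of $H-Z$ with weights at most $Kn^{1-k}$. Then we can decide in time $C^{|Z|+1}n^{O(k)}$ whether $H$ has a perfect matching, and if so find one in the same expected time. If $Z=\emptyset$, then $H$ has a matching missing at most $C$ vertices.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:fpt} assuming Theorem~\ref{thm:pm}]
We may assume $0\le km\le n$. Add to $V=V(H)$ a set $Q$ of $n$ vertices and a set $P$ of $(k-1)(2n-km)$ vertices. Add all edges with one vertex in $V\cup Q$ and $k-1$ in $P$. The resulting $k$-graph $H'$ has at most $2kn$ vertices, and it has a perfect matching exactly when $H$ has a matching of size $m$.

By linear programming, find a fractional matching of $H$ of size $m_0=\min\{m,\lfloor\nu_K(H)\rfloor\}$ with weights at most $Kn^{1-k}$. Choose $Z\sub Q$ of size $k(m-m_0)\le k(c+1)$. Spread the unused capacity of each vertex of $(V\cup Q)\sm Z$ evenly over its new edges. These capacities add up to $2n-km$, so we get a perfect fractional matching of $H'-Z$ with weights at most $Kn^{1-k}$. Apply Theorem~\ref{thm:pm} with $(2k)^{k-1}K$ in place of $K$.

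For the first assertion, take $m=\lfloor\nu_K(H)\rfloor$, so that $Z=\emptyset$. A matching of $H'$ has at most $2n-km$ new edges. If it misses at most $C$ vertices, then it has at least $m-C/k$ edges of $H$.
\end{proof}

\subsection{A partition and its lattice}
Let $H$, $Z$ and $x$ be as in Theorem~\ref{thm:pm}, and write $V=V(H)$. The \emph{index} of a set with respect to a partition is the vector of its intersection sizes with the parts. We use the lattices of \cite{KM,KKM}, together with a version of the reachability of Lo and Markstr\"om \cite{LM} and the lattice-based absorption of Han \cite{Han}. Setting absorbers aside could create a space barrier, so we find them inside the matching given by the nibble. Put $T(d)=\big((d+1)2^{(d+1)^k}\big)^k$. As usual, $\gamma\ll\gamma'$ means that $\gamma$ is small enough in terms of $\gamma'$.

\begin{lemma}\label{lem:part}
There is $\e_0=\e_0(k,K)>0$ such that, if $n$ is large and $|Z|\le\e_0n$, we can find in time $n^{O(k)}$ a partition $V_0,\dots,V_d$ of $V$, a number $\e$ with $\e_0\le\e\le(10kKT(d))^{-3}$, and a set $I$ of indices such that
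\begin{enumerate}[label=\textup{(\roman*)}]
\item the edges with index outside $I$ have total weight at most $\e n$;
\item if $|Y|\le\sqrt\e n$ and the index of $V\sm Y$ is an integer combination of members of $I$, then $H-Y$ has a perfect matching, which can be found in expected time $n^{O(k)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_1$ consist of the edges of weight at least $n^{1-k}/2$. Every vertex outside $Z$ has degree at least $n^{k-1}/(2K)$ in $H_1$. Define a graph $J$ on $V\sm Z$, with loops, by joining $u$ and $v$ if at least $n^{k-1}/(8K^2)$ sets $S$ of size $k-1$ have $S\cup\{u\},S\cup\{v\}\in H_1$. By inclusion--exclusion, any $4K$ vertices include two that are adjacent.

Choose $\e_0=\gamma_0\ll\gamma_1\ll\dots\ll\gamma_{4K}\ll1/(kK)$. At step $j=1,2,\dots$, if the current graph has a vertex of degree less than $\gamma_jn$, delete it and its neighbours. The chosen vertices are pairwise non-adjacent, so we stop at some $j\le4K$. Let $V_0$ consist of $Z$ and the deleted vertices. Then $|V_0|\le3\gamma_{j-1}n$, and $J-V_0$ has minimum degree at least $\gamma n$, where $\gamma=\gamma_j$.

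Next we extract disjoint \emph{cores} from $V\sm V_0$ by dependent random choice \cite{FS}, as long as the set $W$ of remaining vertices has size at least $\gamma n/2$. By Tur\'an's theorem, $J[W]$ has average degree at least $|W|/(4K)$. Call an ordered pair \emph{bad} if it has fewer than $|W|/(320K^2)$ common neighbours in $W$. By averaging, some neighbourhood $W'$ in $J[W]$ contains $b$ bad pairs, where $|W'|^2-10b\ge|W|^2/(32K^2)$. The core consists of the vertices of $W'$ with at most $|W'|/5$ bad partners in $W'$. It has size at least $|W'|/2\ge\gamma n/(24K)$, and any two of its vertices are joined by $\Omega(n^3)$ walks of length $4$.

We obtain $d\le24K/\gamma$ cores. Each vertex outside $V_0$ has at least $\gamma n/(2d)$ neighbours in some core, say the $i$th, and we put it in $V_i$. Any two vertices of $V_i$, $i\ge1$, are then joined by at least $\alpha n^5$ walks of length $6$, where $\alpha>0$ depends only on $\gamma$ and $K$.

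The number of indices of edges is bounded in terms of $\gamma$. So by pigeonholing among finitely many scales, we can find $\gamma_{j-1}\ll\e\ll\mu\ll\gamma$ such that (i) holds for the set $I$ of indices of weight at least $\mu n$. As $|V_0|<\mu n$, the members of $I$ vanish on $V_0$. In the rest of the proof, implicit constants may depend on $\mu$ but not on $\e$.

For each index in $I$, list its edges as $k$-tuples with the vertices in the order of their parts. There are at least $\mu n^k/K$ tuples. Put $\zeta=\mu/(2kK)$. While some proper prefix of a tuple, possibly empty, has fewer than $\zeta n$ possible next vertices, delete all tuples with that prefix. At most $k\zeta n^k$ tuples are deleted, so some remain. A \emph{target} is the set of possible next vertices of a remaining proper prefix. Each target $X$ has size at least $\zeta n$ and lies in one part $V_i$, $i\ge1$.

Given $X$, put $X_6=X$, and for $h=6,\dots,1$ let $X_{h-1}$ be the set of vertices with at least $\alpha\zeta n/7$ neighbours in $X_h$. Then $V_i\sub X_0$. Indeed, a walk of length $6$ from a vertex outside $X_0$ to $X$ must at some step $h$ pass from outside $X_{h-1}$ into $X_h$, so there are fewer than $\alpha\zeta n^6$ such walks. For $u\in X_{h-1}$, let $F(u,X_h)$ be the set of edges $S\cup\{v\}$ with $v\in X_h$ and $S\cup\{u\}\in H$. By the definition of $J$, this set has weight $\Omega(n)$.

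Now let $Y$ be as in (ii). Restrict $x$ to the edges that avoid $Y$ and have index in $I$, which removes weight at most $2\sqrt\e n$. Apply Lemma~\ref{lem:nib} with $\kappa=n^{-1/2}$, repeating its random process until it succeeds. We get a matching $M$ with $\Omega(n)$ edges of each index in $I$ and $\Omega(n)$ edges in each $F(u,X_h)$, which misses a set $U\sub V\sm Y$ of size $O(\sqrt\e n)$. The index of $U$ is an integer combination of members of $I$, and the coefficients can be taken to be $O(|U|)$. Delete edges from $M$ to cancel the negative coefficients. The uncovered set now splits into $O(\sqrt\e n)$ sets of size $k$ with indices in $I$.

If $u\in X_{h-1}$ is uncovered, we can replace an edge $S\cup\{v\}\in M\cap F(u,X_h)$ by $S\cup\{u\}$, so that $v\in X_h$ is uncovered instead. Six such swaps move an uncovered vertex into any target in its part. For each of our $k$-sets, move its vertices in turn into the target given by the vertices already placed. They then form an edge, which we add to the matching. We make only $O(\sqrt\e n)$ swaps in all, so a suitable edge of $M$ is always available.
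\end{proof}

\subsection{The remaining edges}
Fix the output of Lemma~\ref{lem:part}, and put $T=T(d)$ and $\rho=1/(10kKT)$. A vertex is \emph{rich} for an index if it lies in at least $\rho n^{k-1}$ edges of that index. Its \emph{colour} records its part and the indices for which it is rich. The \emph{type} of a set is the vector counting its vertices of each colour. Edges have at most $T$ types, and we write $x_t$ for the total weight of the edges of type $t$.

\begin{lemma}\label{lem:real}
Let $|Y|\le\e n$. Suppose that $V\sm Y$ has type $\sum_ta_tt$, where the sum is over types with $x_t\ge|Y|$ and the $a_t$ are integers with $0\le a_t\le2x_t$. Then $H-Y$ has a perfect matching, which can be found in expected time $n^{O(k)}$.
\end{lemma}

\begin{proof}
Consider the types whose index is outside $I$. Call such a type \emph{flexible} if one of its colours is rich for its index, and \emph{rigid} otherwise.

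Take the rigid types in increasing order of $x_t$, and greedily choose $a_t$ disjoint edges of each, avoiding $Y$. While we treat $t$, at most $|Y|+2kTx_t\le3kTx_t$ vertices are unavailable. Each of them lies in edges of type $t$ of total weight at most $\rho K$. As $3kT\rho K<1$, an edge is always available.

For each flexible type $t$, choose $a_t$ unused vertices of one of its rich colours, all distinct. The hypothesis on the type of $V\sm Y$ shows that there are enough. Extend these vertices greedily to disjoint edges of the corresponding indices. This is possible because, including $Y$, we use at most $3k\e n\le\sqrt\e n<\rho n$ vertices altogether. The index of the remaining set is an integer combination of members of $I$, so Lemma~\ref{lem:part}(ii) completes the matching.
\end{proof}

We also use the sensitivity theorems of Cook, Gerards, Schrijver and Tardos \cite{CGST} in the following form. For each integer matrix $B$ there is $C_B$ such that, if $Ba\le b$ has an integer solution and $Ba^\circ\le b^\circ$ for a real vector $a^\circ$, then $Ba\le b$ has an integer solution with $\|a-a^\circ\|_\infty\le C_B(\|b-b^\circ\|_\infty+1)$.

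\begin{proof}[Proof of Theorem~\ref{thm:pm}]
We may assume that $|Z|+1$ is at most a sufficiently small multiple of $n$, as otherwise dynamic programming over subsets of $V$ is fast enough and the last assertion is trivial. Apply Lemma~\ref{lem:part}. Let $C_1$ be large in terms of $k$ and $T$, and put $C_2=2kTC_1$. Choose $\Theta=C_2^i(|Z|+1)$, with $0\le i\le T$, so that no $x_t$ lies in $(\Theta,C_2\Theta]$. We may assume $C_2\Theta\le\e n$. Call $t$ \emph{rare} if $x_t\le\Theta$. Put $a^\circ_t=0$ for rare $t$ and $a^\circ_t=x_t$ otherwise. If $\mathbf n$ is the type of $V$, then $\|\mathbf n-\sum_ta^\circ_tt\|_1\le2kT\Theta$.

We claim that $H$ has a perfect matching if and only if there is a non-negative integer vector $a$ such that
\begin{enumerate}[label=(\alph*)]
\item $\sum_ta_tt=\mathbf n$ and $\|a-a^\circ\|_\infty\le C_1\Theta$;
\item $H$ has a matching consisting of exactly $a_t$ edges of each rare type $t$.
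\end{enumerate}
Given (a) and (b), let $Y$ be the vertex set of the matching in (b). Then $|Y|\le C_2\Theta$, and Lemma~\ref{lem:real} applies to the types that are not rare. Conversely, suppose that a perfect matching has $b_t$ edges of each type $t$. Then the system
\[\textstyle\sum_ta_tt=\mathbf n,\qquad a\ge0,\qquad a_t\le b_t\ \text{ for rare }t\]
has an integer solution, and $a^\circ$ satisfies it up to an error $2kT\Theta$. So it has an integer solution satisfying (a), and part of the perfect matching witnesses (b).

There are at most $(2C_1\Theta+1)^T=2^{O(\Theta)}$ vectors satisfying (a). For each of them we test (b) by colour-coding \cite{AYZ}, which is also the source of the dependence on $c$ in \cite{HK}. Namely, take a family of $2^{O(\Theta)}\log n$ maps from $V$ to a set of size $O(\Theta)$ such that every set of at most $C_2\Theta$ vertices is mapped injectively by one of them. For each map, add edges of the required types in a fixed order, by dynamic programming over subsets of the image. The total time is $2^{O(\Theta)}n^{O(k)}$, and $\Theta=O(|Z|+1)$.

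Finally, if $Z=\emptyset$, apply Lemma~\ref{lem:real} with $a_t=\lfloor a_t^\circ\rfloor$ and any set $Y$ of type $\mathbf n-\sum_ta_tt$. This set has size at most $kT\Theta=O(1)$.
\end{proof}

\section{Concluding remarks}

The proof of Theorem~\ref{thm:main} uses nothing about $F$ beyond its number of vertices. As Section~\ref{sec:proc} shows, it applies equally to packings by several shapes, with an arbitrary value in $[0,1]$ attached to each copy.

For $r\ge2$ our result is not exact. The factor $n^\e$ comes from the polynomial ratio between consecutive reserves, and we do not know whether it is needed. Theorem~\ref{thm:fpt} answers the following question positively for $r=1$.

\begin{problem}
Fix $F$ and $K$. Can every fractional $F$-packing with weights at most $Kn^{r-q}$ be rounded with a loss of $O(n^{r-1})$ copies?
\end{problem}

\end{document}
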